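\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Fb}{\overline F}
\newcommand{\bG}{\mathbf G}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\et}{\mathrm{\acute et}}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
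\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}

\title{Phantom Abelian Motives for hyper-K\"ahler Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyper-K\"ahler variety over a number field $F$, of any deformation type and any second Betti number.
We construct an abelian motive over $F$ itself, with rational coefficients, which has the same Hodge structures and the same integral $\ell$-adic Galois representations as $X$ in every degree and for every $\ell$.
As consequences, the possibly disconnected $\ell$-adic monodromy groups of $X$ have a common form over $\Q$, and the third cohomology of $X$ comes from an abelian variety over $F$.
We do not prove that the motive of $X$ is itself abelian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hyper-K\"ahler varieties and abelian motives}
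Let $X$ be a hyper-K\"ahler variety over a number field $F$.
Thus $X$ is smooth, projective and geometrically simply connected, and its global $2$-forms are the multiples of one symplectic form.
The Andr\'e motive of $X$ is expected to be \emph{abelian}, that is, to lie in the Tannakian category generated by abelian varieties.
Andr\'e \cite{AndreHK} proved this in degree two when $b_2(X)\geq4$.
Soldatenkov \cite{Soldatenkov} and Floccari--Fu--Zhang \cite{FFZ} proved it in all degrees for the four known deformation types.

For an arbitrary deformation type, Ito and Zou \cite{IZ}, building on Tang and Zou \cite{TZ}, proved the Mumford--Tate conjecture.
When $b_2(X)\geq4$, they also express the Galois action on the cohomology of $X$ through a Kuga--Satake abelian variety.
That comparison requires a finite extension of $F$, and the two actions can differ even when the Kuga--Satake variety is defined over $F$ \cite[Example~5.11]{IZ}.

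If the motive of $X$ is abelian, then its Galois representations come from an abelian motive with no extension of the ground field or of the coefficients.
We prove this consequence unconditionally.
Following Mazur's terminology for abelian varieties, we call the resulting motive a \emph{phantom}.

\begin{mainthm}\label{main:phantom}
Let $X$ be a hyper-K\"ahler variety over a number field $F$.
For every $i$, there is an abelian motive $M^i$ over $F$, with coefficients in $\Q$, having the following properties.
\begin{enumerate}
\item For every prime $\ell$, there is a $G_F$-equivariant isomorphism $M^i_\ell\simeq H^i_\et(X_{\Fb},\Q_\ell)$.
\item For every embedding $F\hookrightarrow\C$, the Betti realization of $M^i$ is isomorphic to $H^i_B(X_\C,\Q)$ as a rational Hodge structure.
\item There is a lattice $\Lambda\subset M^i_B$ such that $\Lambda\otimes\Z_\ell$ is $G_F$-stable and isomorphic to the $G_F$-module $H^i_\et(X_{\Fb},\Z_\ell)/\mathrm{torsion}$ for every $\ell$.
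\end{enumerate}
\end{mainthm}

The main step is a descent theorem which applies to any smooth projective variety and has a hypothesis at only one prime.

\begin{mainthm}\label{main:descent}
Let $Y$ be a smooth projective variety over $F$, and let $H_\ell$ be the semisimplification of $H^i_\et(Y_{\Fb},\Q_\ell)$.
Let $A$ be an abelian variety over a finite extension $F'/F$ which satisfies the Mumford--Tate conjecture.
Suppose that, for one prime $\ell_0$, the $G_{F'}$-representation $H_{\ell_0}$ lies in the Tannakian category generated by $H^1_\et(A_{\Fb},\Q_{\ell_0})$.
Then there is an abelian motive $M$ over $F$, with coefficients in $\Q$, such that $M_\ell\simeq H_\ell$ for every $\ell$.
In particular, the weight--monodromy conjecture holds for $Y$ in degree $i$, at every finite place and for every $\ell$.
\end{mainthm}

The closest earlier work is that of Patrikis \cite{Patrikis}, who constructs Kuga--Satake lifts of $H^2$ over the ground field after enlarging the coefficients.
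From his work we take the method of cutting a motive out of a Weil restriction.
The use of local invariants of the endomorphism algebra to descend the coefficients follows Patrikis--Voloch--Zarhin \cite{PVZ}, who treat weight one under standard conjectures.
Here the finite places are handled by the representations $H_\ell$, and the real places by the sign of the Lefschetz pairing.
The required compatibility of Frobenius traces comes from the recent proof of Milne's rationality conjecture \cite{OpenAI}.

\subsection{Applications over the ground field}
The Mumford--Tate conjecture describes only the identity component of an $\ell$-adic monodromy group.
Serre's conjectures \cite{SerreMotives} predict that the whole group, together with its Frobenius classes, is independent of $\ell$.

\begin{mainthm}\label{main:form}
Let $X$ be a hyper-K\"ahler variety over $F$.
There are a reductive $\Q$-subgroup $\bG^+\subset\prod_i\GL(H^i_B(X_\C,\Q))$ with identity component $\MT(X_\C)$, and representations
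\[
\phi_\ell\colon G_F\longrightarrow\bG^+(\Q_\ell)
\]
with Zariski dense image, such that $\phi_\ell$ is isomorphic to $H^\bullet_\et(X_{\Fb},\Q_\ell)$ as a graded representation for every $\ell$.
For almost all places $v$, the image of $\phi_\ell(\Frob_v)$ in the adjoint quotient of $\bG^+$ is a rational point independent of $\ell$, provided $v\nmid\ell$.
\end{mainthm}

Mazur asked whether cohomology of Hodge level one always comes from an abelian variety over the ground field.
Achter--Casalaina-Martin--Vial \cite{ACMV} answered this for the part of $H^3$ of geometric coniveau one.
For hyper-K\"ahler varieties, no assumption on algebraic cycles is needed.

\begin{mainthm}\label{main:Mazur}
For every hyper-K\"ahler variety $X$ over $F$, there is an abelian variety $J$ over $F$ such that
\[
H^1_\et(J_{\Fb},\Z_\ell)(-1)\simeq H^3_\et(X_{\Fb},\Z_\ell)/\mathrm{torsion}
\]
as $G_F$-modules for every $\ell$.
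\end{mainthm}

These theorems refine \cite{IZ} and depend on it, and they fall short of the main open problems in the subject.
The isomorphisms in Theorem~\ref{main:phantom} are not shown to come from a single motivated cycle or to respect cup products.
We therefore do not prove that the motive of $X$ is abelian, or that its Hodge classes are absolute Hodge.
Nor do we prove any new case of the Mumford--Tate conjecture for abelian varieties.

\subsection*{Outline}
Section~\ref{sec:motives} studies abelian motives for which the Mumford--Tate conjecture is known.
Section~\ref{sec:descent} proves Theorem~\ref{main:descent}.
Section~\ref{sec:HK} verifies its hypothesis for hyper-K\"ahler varieties, including those with $b_2=3$, and deduces the other theorems.

\subsection*{Notation and conventions}
We fix an embedding $\Fb\hookrightarrow\C$ and put $G_F=\Gal(\Fb/F)$.
Frobenius elements are geometric.
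Motives are those of Andr\'e \cite{AndreMotives}, with rational coefficients, and $M_B$ and $M_\ell$ denote the Betti and $\ell$-adic realizations.
A reductive group may be disconnected.

\section{Admissible abelian motives}\label{sec:motives}

\subsection{Tate classes}
We use the following facts from \cite{AndreMotives}.
Motives over $F$ form a semisimple, graded, polarizable Tannakian category.
The group $G_F$ acts through a finite quotient on $\Hom(M_{\Fb},N_{\Fb})$, and its invariants are $\Hom(M,N)$.
If $M$ and $N$ are abelian, then $\Hom(M_{\Fb},N_{\Fb})$ is the space of morphisms of Hodge structures $M_B\to N_B$.

Artin motives are abelian, since $h(\operatorname{Spec}F')(-1)$ is a summand of $h^2(\Res_{F'/F}C)$ for any elliptic curve $C$ over $F'$.
More generally, the Weil restriction $\Res_{F'/F}N$ of an abelian motive $N$ over $F'$ is abelian.
Indeed, every abelian variety over $F'$ is a quotient of one defined over $F$.
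Hence $N$ is a summand of $P_{F'}$ for an abelian motive $P$ over $F$, and $\Res_{F'/F}N$ is a summand of $P\otimes h(\operatorname{Spec}F')$.
Its $\ell$-adic realization is the representation induced from $N_\ell$.

\begin{defn}
An abelian motive $M$ is \emph{admissible} if $M_{\Fb}$ lies in the Tannakian category generated by an abelian variety satisfying the Mumford--Tate conjecture.
\end{defn}

For an abelian variety, the Mumford--Tate conjecture says that motivated classes span the Tate classes on all its powers.
It is therefore independent of the complex embedding and stable under Galois conjugation.
By Commelin's theorem \cite{Commelin}, it holds for a product of abelian varieties if it holds for the factors.
Admissibility is thus independent of the embedding, and is preserved by direct sums, summands, tensor products, duals and Weil restriction.

\begin{lem}\label{lem:Tate}
Let $M$ and $N$ be admissible motives over $F$.
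Then $M_\ell$ is semisimple and
\[
\Hom(M,N)\otimes\Q_\ell=\Hom_{G_F}(M_\ell,N_\ell).
\]
If $M_\ell\simeq N_\ell$ for one $\ell$, then $M\simeq N$.
\end{lem}

\begin{proof}
Choose one abelian variety $A$ which witnesses the admissibility of both motives.
A sufficiently small open normal subgroup $U\subset G_F$ acts on $M_\ell$ and $N_\ell$ through a Zariski dense subgroup of $\MT(A_\C)_{\Q_\ell}$.
This group is reductive, so $M_\ell$ is semisimple for $U$, and hence for $G_F$.
Moreover,
\[
\Hom_U(M_\ell,N_\ell)=\Hom_{\MT(A_\C)}(M_B,N_B)\otimes\Q_\ell=\Hom(M_{\Fb},N_{\Fb})\otimes\Q_\ell.
\]
Taking $G_F$-invariants gives the formula.
If $M_\ell\simeq N_\ell$, the determinant is a nonzero polynomial on $\Hom(M,N)$, so it is nonzero at some rational point.
\end{proof}

\subsection{Frobenius traces}
A \emph{Lefschetz class} is a polynomial with rational coefficients in divisor classes.

\begin{thm}[{\cite{OpenAI}; see \cite[Theorem~1.5]{MilneReport}}]\label{thm:rationality}
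Let $B$ be an abelian variety over $\Qb$ with good reduction at a place above $p$.
The intersection number of the specialization of an absolute Hodge class on $B$ with a Lefschetz class of complementary degree on the reduction is rational and independent of $\ell\neq p$.
\end{thm}

\begin{lem}\label{lem:traces}
Let $M$ be an abelian motive over $F$.
There is a finite set $\Sigma$ of places with the following property.
For every $N$ in the Tannakian category generated by $M$, every $e\in\End(N)$ and every $v\notin\Sigma$, the number $\tr(e\circ\Frob_v\mid N_\ell)$ is rational and independent of $\ell$, provided $v\nmid\ell$.
\end{lem}

\begin{proof}
Choose an abelian variety $B$ over $F$ whose Tannakian category contains $M$, and let $\Sigma$ be its set of bad places.
Every such $N$ is a summand of a finite sum of motives $h^a(B^k)(b)$.
Extend $e$ by zero and consider its diagonal blocks.
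This reduces us to $N=h^a(B^k)$, since a Tate twist changes the trace by a rational factor.

Now $e$ is a Hodge class on $B^k\times B^k$, and hence is absolute Hodge \cite{Deligne}.
Up to sign, the trace is the intersection number of its specialization with the transposed graph of the Frobenius endomorphism.
The graph of a homomorphism of abelian varieties is a Lefschetz class \cite[Section~5]{MilneLefschetz}, so Theorem~\ref{thm:rationality} applies.
\end{proof}

Let $S$ be a simple admissible motive.
Then $D=\End(S)$ is a division algebra, of dimension $d^2$ over its center $Z$.
By Lemma~\ref{lem:Tate}, we have
\begin{equation}\label{eq:simple}
S_\ell\otimes\Qb_\ell\simeq\bigoplus_{\iota\colon Z\hookrightarrow\Qb_\ell}S_\iota^{\oplus d},
\end{equation}
where $Z$ acts through $\iota$ on the summand indexed by $\iota$, and each $S_\iota$ is irreducible.
The same lemma shows that $S_\iota$ determines both $\iota$ and the isomorphism class of $S$.

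\begin{lem}\label{lem:simple traces}
For almost all $v$, there is an element $t_S(v)\in Z$ such that $\tr(\Frob_v\mid S_\iota)=\iota(t_S(v))$ for every $\iota\colon Z\hookrightarrow\Qb_\ell$ with $v\nmid\ell$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:traces}, the function $z\mapsto d^{-1}\tr(z\circ\Frob_v\mid S_\ell)$ is a $\Q$-valued linear form on $Z$ which does not depend on $\ell$.
Write it as $z\mapsto\operatorname{Tr}_{Z/\Q}(z\,t_S(v))$.
By \eqref{eq:simple},
\[
\sum_\iota\iota(z)\tr(\Frob_v\mid S_\iota)=\sum_\iota\iota(z)\,\iota(t_S(v))
\]
for all $z\in Z$.
The embeddings $\iota$ are linearly independent, which gives the assertion.
\end{proof}

\subsection{Galois-stable lattices}

\begin{lem}\label{lem:lattices}
Let $M$ be an admissible motive over $F$.
For almost all $\ell$, any two $G_F$-stable lattices in $M_\ell$ are isomorphic as $G_F$-modules.
\end{lem}

\begin{proof}
Choose a finite Galois extension $F'/F$ and an abelian variety $A$ over $F'$ satisfying the Mumford--Tate conjecture, such that $G_{F'}$ acts on $H^1_\et(A_{\Fb},\Q_\ell)$ and $M_\ell$ through $\MT(A_\C)(\Q_\ell)$ for all $\ell$.
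Let $\cO$ be an order in the semisimple subalgebra of $\End_\Q(M_B)$ spanned by $\MT(A_\C)$.
After inverting an integer, $\MT(A_\C)$ extends to a reductive group scheme $\cG$ with connected fibers, of dimension $r$ say, which maps to the units of $\cO$.
For almost all $\ell$, the $\Z_\ell$-algebra $\cO_\ell=\cO\otimes\Z_\ell$ is separable, and no nonzero linear form on $\cO/\ell\cO$ vanishes identically on $\cG_{\F_\ell}$.

Such a linear form cuts out a hypersurface of bounded degree in $\cG_{\F_\ell}$, so it has $O(\ell^{r-1})$ zeros in $\cG(\F_\ell)$.
On the other hand, Cadoret and Moonen \cite{CM} proved that the Mumford--Tate conjecture for $A$ implies that the Galois image has bounded index in $\cG(\Z_\ell)$.
Its reduction therefore has at least $c\ell^r$ elements, for a constant $c>0$.
It follows that the image of $G_{F'}$ spans $\cO/\ell\cO$ for large $\ell$, and hence spans $\cO_\ell$ by Nakayama's lemma.

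The $\Z_\ell$-span of $G_F$ in $\End(M_\ell)$ is then a quotient of a crossed product of $\cO_\ell$ by $\Gal(F'/F)$.
If $\ell\nmid[F':F]$, this span is a separable order, and hence a maximal order.
A lattice over a maximal $\Z_\ell$-order is determined up to isomorphism by the module it spans over $\Q_\ell$ \cite[Section~18]{Reiner}.
\end{proof}

\section{Descent of compatible systems}\label{sec:descent}

\subsection{Descent of the ground field and of the coefficients}

\begin{prop}\label{prop:descent}
For each prime $\ell$, let $H_\ell$ be a continuous semisimple representation of $G_F$ over $\Q_\ell$, unramified almost everywhere.
Assume that there are rational numbers $a_v$ such that, for each $\ell$, we have $\tr(\Frob_v\mid H_\ell)=a_v$ for almost all $v$.
Assume also that the following hold for one prime $\ell_0$.
\begin{enumerate}
\item $H_{\ell_0}$ carries a nondegenerate $(-1)^i$-symmetric equivariant pairing with values in $\Q_{\ell_0}(-i)$.
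\item There are a finite extension $F'/F$ and an admissible motive $N$ of weight $i$ over $F'$ such that $H_{\ell_0}|_{G_{F'}}$ embeds in $N_{\ell_0}$.
\end{enumerate}
Then there is an admissible motive $M$ over $F$, unique up to isomorphism, with $M_\ell\simeq H_\ell$ for all $\ell$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma~\ref{lem:Tate}.

\emph{Step 1: the multiplicities are independent of $\ell$.}
By (2) and Frobenius reciprocity, $H_{\ell_0}$ embeds in the realization of the admissible motive $\Res_{F'/F}N$.
Let $S_1,\dots,S_n$ be the distinct simple summands of this motive.
They have weight $i$.
Let $D_j$, $Z_j$, $d_j$ and $t_j(v)$ be the data attached to $S_j$ above.
Fix $\kappa_0\colon\Qb\hookrightarrow\Qb_{\ell_0}$.
There are integers $m_{j,\tau}\geq0$ such that
\[
H_{\ell_0}\otimes\Qb_{\ell_0}\simeq\bigoplus_j\ \bigoplus_{\tau\colon Z_j\hookrightarrow\Qb}S_{j,\kappa_0\tau}^{\oplus m_{j,\tau}}.
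\]
By Lemma~\ref{lem:simple traces}, the identity $a_v=\sum_{j,\tau}m_{j,\tau}\,\tau(t_j(v))$ holds in $\Qb$ for almost all $v$.

Apply to this identity an arbitrary embedding $\kappa\colon\Qb\hookrightarrow\Qb_\ell$, for an arbitrary prime $\ell$.
The left side is unchanged because it is rational.
The theorems of Chebotarev and Brauer--Nesbitt give
\begin{equation}\label{eq:multiplicities}
H_\ell\otimes\Qb_\ell\simeq\bigoplus_{j,\tau}S_{j,\kappa\tau}^{\oplus m_{j,\tau}}.
\end{equation}
Comparing \eqref{eq:multiplicities} for $\kappa$ and for $\kappa\sigma$, with $\sigma\in G_\Q$, shows that $m_{j,\sigma\tau}=m_{j,\tau}$.
Thus $m_j=m_{j,\tau}$ does not depend on $\tau$.

By \eqref{eq:simple}, it now suffices to prove that $d_j$ divides $m_j$, for then we can take
\[
M=\bigoplus_jS_j^{\oplus m_j/d_j}.
\]
Fix $j$ and drop it from the notation.
By the Albert--Brauer--Hasse--Noether theorem, $d$ is the least common multiple of the local indices of $D$.
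We show that each local index divides $m$.

\emph{Step 2: the finite places.}
Let $\lambda\mid\ell$ be a place of $Z$, and write $D\otimes_ZZ_\lambda=\mathrm M_r(\Delta)$, where $\Delta$ is a division algebra of index $s$ and $rs=d$.
The space $\Hom_{G_F}(S_\ell,H_\ell)$ is a right module over $D\otimes\Q_\ell$.
By \eqref{eq:simple} and \eqref{eq:multiplicities}, its $\lambda$-component has dimension $dm$ over $Z_\lambda$.
The simple $\mathrm M_r(\Delta)$-module has dimension $rs^2=ds$.
Hence $s$ divides $m$.

\emph{Step 3: the real places.}
Suppose that $D$ is ramified at a real place of $Z$.
We must show that $m$ is even.
Choose a polarization $\psi\colon S\otimes S\to\Q(-i)$.
It is $(-1)^i$-symmetric, and its adjoint involution $\dagger$ on $D$ is positive.
As $Z$ has a real place, it is totally real and $\dagger$ fixes it.
A positive involution of a matrix algebra over Hamilton's quaternions is symplectic.
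The type of an involution is unchanged by extension of scalars, so $\dagger$ is symplectic on $D\otimes_{Z,\iota}\Qb_{\ell_0}$ for every $\iota$.

Fix $\iota$, and write the corresponding summand of \eqref{eq:simple} as $S_\iota\otimes W$, with $\dim W=d$.
Since $\dagger$ fixes $Z$, the form $\psi$ is nondegenerate on this summand.
By Schur's lemma, it equals $b\otimes\beta$, where $b$ is the essentially unique equivariant pairing on $S_\iota$ with values in $\Qb_{\ell_0}(-i)$.
The adjoint involution of $\beta$ is $\dagger$, so $\beta$ is alternating.
Consequently $b$ is $(-1)^{i+1}$-symmetric.

Since $S_\iota\simeq S_\iota^\vee(-i)$, the pairing in (1) is nondegenerate on the $S_\iota$-isotypic component of $H_{\ell_0}\otimes\Qb_{\ell_0}$.
It has the form $b\otimes\beta'$, where $\beta'$ is a nondegenerate form on a space of dimension $m$.
As $b\otimes\beta'$ is $(-1)^i$-symmetric, $\beta'$ is alternating.
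Hence $m$ is even.
\end{proof}

\subsection{Proof of Theorem~\ref{main:descent}}
By the Weil conjectures, the representations $H_\ell$ are pure of weight $i$ and have rational Frobenius traces independent of $\ell$.
The hypothesis on $A$ then gives condition (2) of Proposition~\ref{prop:descent}.

We check condition (1).
Poincar\'e duality and hard Lefschetz, applied to an ample class defined over $F$, give a nondegenerate $(-1)^i$-symmetric pairing on $H^i_\et(Y_{\Fb},\Q_{\ell_0})$.
Let $W$ be a maximal totally isotropic subrepresentation.
Every irreducible subrepresentation of $W^\perp/W$ is nondegenerate, so $W^\perp/W$ is semisimple.
Thus
\[
H_{\ell_0}\simeq(W^\perp/W)\oplus W^{\mathrm{ss}}\oplus(W^{\mathrm{ss}})^\vee(-i),
\]
and the last two summands carry a hyperbolic pairing of the required sign.
Proposition~\ref{prop:descent} now produces $M$.

The weight--monodromy conjecture holds for abelian varieties for all $\ell$, including the residue characteristic.
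It passes to Tate twists and direct summands, so it holds for $M_\ell$.
It asserts that the powers of the monodromy operator give isomorphisms between the pieces of Frobenius weights $i+k$ and $i-k$.
Taking these pieces is an exact functor, so the assertion passes from the semisimplification to $H^i_\et(Y_{\Fb},\Q_\ell)$.
\qed

\section{Phantom motives of hyper-K\"ahler varieties}\label{sec:HK}

Let $X$ be a hyper-K\"ahler variety over $F$, and let $\bG=\MT(X_\C)$ be the Mumford--Tate group of its total cohomology.

\subsection{Comparison over a finite extension}
We use the following results of Ito--Zou, which rest on \cite{AndreHK,TZ}.

\begin{thm}[{\cite[Theorem~2.5 and Sections~4.1 and~5.2]{IZ}}]\label{thm:IZ}
\leavevmode
\begin{enumerate}
\item For every $\ell$, the representation $H^\bullet_\et(X_{\Fb},\Q_\ell)$ is semisimple, and its connected algebraic monodromy group is $\bG_{\Q_\ell}$.
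Over one finite extension $F'/F$, it is given for all $\ell$ by a homomorphism $\phi_{X,\ell}\colon G_{F'}\to\bG(\Q_\ell)$.
\item The action $p_2$ of $\bG$ on $H^2_B(X_\C,\Q)$ has finite kernel.
\item Suppose that $b_2(X)\geq4$.
After enlarging $F'$, there are an abelian variety $A$ over $F'$ and an isogeny $R\colon\MT(A_\C)\to\bG$, compatible with the Hodge structures, such that $\phi_{X,\ell}=R\circ\phi_{A,\ell}$ for all $\ell$.
Here $\phi_{A,\ell}\colon G_{F'}\to\MT(A_\C)(\Q_\ell)$ is the action on $H^1_\et(A_{\Fb},\Q_\ell)$.
\end{enumerate}
\end{thm}

The next proposition includes the case $b_2(X)=3$, in which Theorem~\ref{thm:IZ}(3) does not apply.

\begin{prop}\label{prop:potential}
There are a finite extension $F'/F$, a prime $\ell_0$, and admissible motives $N^i$ over $F'$ such that $N^i_B\simeq H^i_B(X_\C,\Q)$ as Hodge structures and $N^i_{\ell_0}\simeq H^i_\et(X_{\Fb},\Q_{\ell_0})$ as $G_{F'}$-representations.
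\end{prop}

\begin{proof}
Suppose first that $b_2(X)\geq4$, and take $A$ and $R$ as in Theorem~\ref{thm:IZ}(3).
The image of $R\circ\phi_{A,\ell}$ is Zariski dense and $R$ is an isogeny, so $A$ satisfies the Mumford--Tate conjecture.
After enlarging $F'$, the motivic Galois group of $A$ is $\MT(A_\C)$.
Let $N^i$ be the motive corresponding to its action on $H^i_B(X_\C,\Q)$ through $R$.

Suppose now that $b_2(X)=3$.
Write $H^2_B(X_\C,\Q)(1)=\Q h\oplus U$, where $h$ is an ample class defined over $F$ and $U$ is the primitive part.
Then $U$ is a definite quadratic space of dimension two, of type $\{(1,-1),(-1,1)\}$.
The group $\SO(U)$ is the norm-one torus of an imaginary quadratic field $K\subset\C$.
By Theorem~\ref{thm:IZ}(2), $\bG$ is a torus isogenous to $T=\Res_{K/\Q}\mathbb G_m$.
Its Hodge cocharacter is therefore defined over $K$, and the norm of this cocharacter is a homomorphism $R\colon T\to\bG$.

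Let $A$ be an elliptic curve with complex multiplication by $K$.
It satisfies the Mumford--Tate conjecture, its Mumford--Tate group is $T$, and $R$ is compatible with the Hodge structures.
Take $F'$ large enough to contain $K$ and to define $A$ with its endomorphisms.
Define $N^i$ through $R$ as before.
It remains to compare the Galois actions at one prime.

At a good place $v$ of $F'$, Frobenius acts on $U\otimes\Q_\ell$ by an element of $\SO(U)(\Q_\ell)$.
Its characteristic polynomial is rational and independent of $\ell$.
This polynomial splits over $\Q_\ell$ for almost all $\ell$ which split in $K$, so its roots belong to $K$.
Fix a split prime $\ell_0$ and an embedding $K\subset\Q_{\ell_0}$.
Then $U\otimes\Q_{\ell_0}=\chi\oplus\chi^{-1}$ for a Hodge--Tate character $\chi$ whose Frobenius values lie in $K$.

By Tate's theorem on Hodge--Tate characters \cite[Chapter~III]{SerreAbelian}, $\chi$ comes from an algebraic Hecke character with values in $K$.
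Its infinity type is an algebraic homomorphism $F'^\times\to K^\times$, and so equals $\mathrm N_{F'/K}^{a}\overline{\mathrm N}_{F'/K}^{\,b}$ for some integers $a,b$.
The weight of $\chi$ is zero and its Hodge--Tate weights are $\pm1$, so $(a,b)=\pm(1,-1)$.
We also have $H^1_\et(A_{\Fb},\Q_{\ell_0})=\xi\oplus\xi'$, where $\xi/\xi'$ has one of these two infinity types.
Hence $\chi=(\xi/\xi')^{\pm1}$ on an open subgroup of $G_{F'}$.

Let $c$ be the automorphism of $T$ induced by complex conjugation on $K$.
The weights of $p_2\circ R$ are $z\bar z$, $z^2$ and $\bar z^2$.
The preceding paragraph thus shows that
\[
p_2\circ\phi_{X,\ell_0}=p_2\circ R\circ c^\epsilon\circ\phi_{A,\ell_0}
\]
on an open subgroup, for some $\epsilon\in\{0,1\}$.
Since $p_2$ has finite kernel, $\phi_{X,\ell_0}=R\circ c^\epsilon\circ\phi_{A,\ell_0}$ on a smaller open subgroup.
The weights of a representation of $T$ defined over $\Q$ are stable under $c$, so such a representation is isomorphic to its twist by $c$.
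After enlarging $F'$, we obtain $N^i_{\ell_0}\simeq H^i_\et(X_{\Fb},\Q_{\ell_0})$.
\end{proof}

\subsection{Proof of Theorem~\ref{main:phantom}}
Put $H_\ell=H^i_\et(X_{\Fb},\Q_\ell)$.
These representations are semisimple by Theorem~\ref{thm:IZ}(1).
The Weil conjectures, hard Lefschetz and Proposition~\ref{prop:potential} give the other hypotheses of Proposition~\ref{prop:descent}.
We obtain an admissible motive $M^i$ over $F$ which satisfies (1).

The motives $M^i_{F'}$ and $N^i$ have isomorphic $\ell_0$-adic realizations, so they are isomorphic by Lemma~\ref{lem:Tate}.
This proves (2) for the fixed embedding.
The same construction at another embedding gives another admissible motive with the same $\ell$-adic realizations.
It is isomorphic to $M^i$ by uniqueness, so (2) holds at every embedding.

For (3), realize $M^i$ as a summand of a sum of Tate twists of motives of abelian varieties over $F$.
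Intersecting $M^i_B$ with integral Betti cohomology gives a lattice $\Lambda_0$ for which every $\Lambda_0\otimes\Z_\ell$ is $G_F$-stable.
By (1), we may regard $H^i_\et(X_{\Fb},\Z_\ell)/\mathrm{torsion}$ as a second stable lattice $L_\ell\subset M^i_\ell$.
Lemma~\ref{lem:lattices} gives $L_\ell\simeq\Lambda_0\otimes\Z_\ell$ outside a finite set of primes.
Take $\Lambda$ to be the lattice whose completion is $L_\ell$ at those primes and $\Lambda_0\otimes\Z_\ell$ at all others.
\qed

\subsection{Proofs of the applications}

\begin{proof}[Proof of Theorem~\ref{main:form}]
Put $M=\bigoplus_iM^i$, and let $\bG^+$ be its motivic Galois group over $F$.
Use Theorem~\ref{main:phantom}(2) to identify $M_B$ with $H^\bullet_B(X_\C,\Q)$.
Since $M$ is abelian, the identity component of $\bG^+$ is the Mumford--Tate group of $M_B$, which is $\bG$.

Let $\phi_\ell$ be the Galois action on $M_\ell$.
By Lemma~\ref{lem:Tate}, the Zariski closure of its image is reductive and has the same invariants as $\bG^+_{\Q_\ell}$ in every tensor construction on $M_\ell$.
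The two groups are therefore equal.

The conjugation-invariant regular functions on $\bG^+$ are spanned over $\Q$ by the functions $g\mapsto\tr(e\circ g\mid N_B)$, where $N$ lies in the Tannakian category generated by $M$ and $e\in\End(N)$.
The assertion about Frobenius classes now follows from Lemma~\ref{lem:traces}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:Mazur}]
We have $h^{3,0}(X)=0$, so the Betti realization of $P=M^3(1)$ is a polarizable Hodge structure of type $\{(1,0),(0,1)\}$.
Hence $P_\C\simeq h^1(J_0)$ for a complex abelian variety $J_0$.
As $P$ is defined over $F$, every conjugate of $J_0$ under $\Aut(\C/\Fb)$ is isogenous to $J_0$.
There are thus only countably many isomorphism classes of conjugates, so $J_0$ is defined over $\Fb$.

Choose a finite extension $F'/F$ over which $J_0$ and the isomorphism are defined.
Then $P$ is a summand of
\[
\Res_{F'/F}h^1(J_0)=h^1(\Res_{F'/F}J_0).
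\]
The endomorphisms of this motive come from endomorphisms of the abelian variety up to isogeny.
Therefore $P\simeq h^1(J)$ for an isogeny factor $J$ of $\Res_{F'/F}J_0$.
A lattice in $H^1_B(J_\C,\Q)$ all of whose completions are $G_F$-stable is the integral cohomology of an abelian variety $F$-isogenous to $J$.
Applying this to the Tate twist of the lattice in Theorem~\ref{main:phantom}(3) completes the proof.
\end{proof}

\end{document}
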